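\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation*}{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\diag}{diag}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\title{On non-congruence coverings and $1$-forms\\
of compact quotients of Drinfeld's upper half space\\
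in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotetext{2020 \textit{Mathematics Subject Classification}.
Primary: 11G09; Secondary: 14G22, 14G35, 20H05.}

\begin{abstract}
In this paper, we use torsion points of a supersingular Drinfeld module
of rank $n \geq 3$ to construct finitely additive measures which are
invariant under cocompact lattices in $\SL_n$ of a local field of
characteristic $p$. We integrate them to line bundles and $1$-forms on
the corresponding quotients of Drinfeld's upper half space.
These varieties have trivial Albanese variety. We show that nevertheless
their cotangent bundles are globally generated at deep level.
Under a condition on an ideal class, which always holds over $\F_q[t]$,
we show also that their congruence kernel is infinite.
\end{abstract}

\section{Introduction}
Let $K$ be a non-archimedean local field, and let $\bH$ be Drinfeld's
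upper half space of dimension $n-1$ over $K$. It is known by \cite{Mu}
and \cite{Ku} that the quotient $X_\Gamma$ of $\bH$ by a torsion-free
cocompact lattice $\Gamma \subset \mathrm{PGL}_n(K)$ is a smooth
projective variety. Suppose that $n \geq 3$. Then the first Betti number
of $X_\Gamma$ vanishes by \cite{SS}, so that the Albanese variety is
trivial. If $K$ has characteristic zero, Hodge theory shows that
$X_\Gamma$ has no non-zero global $1$-form.

When $K$ has characteristic $p$, this vanishing leaves two questions open.
The first is whether $X_\Gamma$ still has no $1$-forms.
The second concerns lattices coming from division algebras. For them,
$X_\Gamma$ is, up to finite \'etale coverings, a component of a modular
variety of $\mathcal{D}$-elliptic sheaves (cf.\ \cite{LRS}, \cite{BS} and
\cite{Ha}). Level structures give a tower of \'etale coverings, and one
asks whether this tower accounts for the \'etale fundamental group up to
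a finite kernel. This is the congruence subgroup problem for $X_\Gamma$.
Its counterpart in characteristic zero is the problem of Serre \cite{Se}
for lattices in $\mathrm{SU}(n-1,1)$. There, the classical source of
non-congruence coverings is a congruence covering with positive first
Betti number, as in \cite{Ka}. This source is missing for the ball
quotients attached to division algebras in \cite{Cl}, and it is missing
for $X_\Gamma$. We are not aware of an earlier answer to either question
in characteristic $p$.

In this paper, we show that both questions have negative answers.
We consider the lattices attached to a division algebra of degree $n$
over a global function field which has exactly two ramified places, with
invariants $1/n$ and $-1/n$. Up to commensurability, they include the
lattices of Cartwright and Steger \cite{CS}. Our main result is
Theorem \ref{main}, which contains the following assertions:
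\begin{itemize}
\item for a sufficiently small congruence subgroup $\Gamma$, the
cotangent bundle of $X_\Gamma$ is ample and generated by global sections,
and $\dim H^0(X_\Gamma,\Omega^1)$ is unbounded as $\Gamma$ varies;
\item for suitable primes $\ell \neq p$, the congruence kernel has
infinitely many quotients of order $\ell$, and the $\ell$-torsion of
$\Pic(X_\Gamma)$ has rank at least a constant times the $(n+1)$-st root
of the index of $\Gamma$ along a tower.
\end{itemize}

The closest earlier work that we know is \cite{Ro}. There, Robertson
shows that an $\widetilde{A}_{n-1}$-subgroup of $\mathrm{PGL}_n(K)$
preserves no non-zero $\Z$-valued measure on $\mathbb{P}^{n-1}(K)$,
because the relevant group of coinvariants is finite. With finite
coefficients, we find the opposite behaviour. For example, the measures
fixed by some congruence subgroup are dense among all $\F_p$-valued
measures of total mass zero.

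In \S \ref{s2}, we define the measures. Their values are products of
torsion points of a supersingular Drinfeld module, and their additivity
is the distribution relation familiar from modular units (cf.\ \cite{KL}).
The idea of evaluating modular functions at supersingular points, in
order to obtain Eisenstein elements modulo $\ell$ for a definite
quaternion algebra, appears in \cite{Le} and \cite{DHRV}.

In \S \ref{s3}, we compute the action of the lattice on these measures.
The formula \eqref{cocycle} is what allows us to see that they are not
invariant under the whole group $\SL_n(K)$.

In \S \ref{s4}, we pass from measures to units, line bundles and
$1$-forms. The relation between measures and units on $\bH$ is due to
van der Put \cite{vdP} for $n=2$, and is found in \cite{Ge2} and
\cite{Ju} in general. We prove the part which we need, by looking at
the reductions of affinoids in $\bH$.

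In \S \ref{s5}, we state the main theorem and reduce it to
Proposition \ref{key}, an assertion on measures only.
This proposition is proved in \S \ref{s6}.

Our method has two limitations. It says nothing about division algebras
with more ramified places or with other invariants. Furthermore, for a
fixed lattice it does not reach all primes $\ell$, and over a general
function field the existence of one suitable $\ell \neq p$ is guaranteed
only under a condition on an ideal class. The assertions on $1$-forms
need no such condition.

\begin{notation*}
For a locally compact totally disconnected space $Y$, let $S(Y)$ be the
group of locally constant functions $Y \to \Z$ with compact support.
For an abelian group $B$, we set $M(Y,B)=\Hom(S(Y),B)$, and call its
elements measures. If $Y$ is compact, $M_0(Y,B)$ is the subgroup of
measures of total mass zero. A group acting on $Y$ acts on measures by
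$(g\mu)(f)=\mu(f \circ g)$. We write $1_E$ for the characteristic
function of a set $E$, and $q_u$ for the cardinality of the residue field
at a place $u$.
\end{notation*}

\section{Measures attached to torsion points}\label{s2}
In this section, we fix the division algebra, realize it by a Drinfeld
module, and attach a measure to each torsion point of that module.

\subsection{Review on supersingular Drinfeld modules}
Let $F$ be a global function field of characteristic $p$ with constant
field $\F_q$. Let $n \geq 3$. Let $D$ be a central division algebra of
degree $n$ over $F$, whose invariant is $1/n$ at a place $v$, is $-1/n$
at a place $\infty$, and is zero elsewhere. Let $A \subset F$ be the ring
of functions regular outside $\infty$. We identify the other places with
primes of $A$. Let $k$ be an algebraic closure of $A/v$. We regard
$k\{\tau\}$ as the ring of $\F_q$-linear polynomials in $X$ under
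composition, with $\tau=X^q$.

By \cite{Dr2} and \cite{Ge1}, there is a supersingular Drinfeld module
$\phi \colon A \to k\{\tau\}$ of rank $n$ and characteristic $v$, and it
has the following properties.
\begin{itemize}
\item[(D1)] The ring $\cO=\End(\phi) \subset k\{\tau\}$ is a maximal
$A$-order in $D$.
\item[(D2)] For a non-zero ideal $N \subset A$ prime to $v$, the
$N$-torsion $\phi[N] \subset k$ is free of rank $n$ over $A/N$, and
$\cO/N\cO \to \End_A(\phi[N])$ is bijective.
\item[(D3)] There are $s \geq 1$ and a generator $b$ of a positive power
of $v$ such that $\tau^s=\phi_b$.
\end{itemize}
We may conjugate $\phi$ by an element of $k^\times$. This multiplies all
torsion points by one constant, and we call it rescaling.

The function $-\deg_\tau$ on $\cO$ extends to a valuation of $D$ lying
over $\infty$. Since $D_\infty$ is a division algebra, each subfield of
$D$ containing $F$ has only one place over $\infty$. Hence $-\deg_\tau$
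is a positive multiple of the valuation of $D_\infty$.

\begin{lemma}\label{Nl}
Let $\ell \neq p$ be a prime. There are a non-zero ideal $N_\ell$ prime
to $v$ and $y,y' \in k^\times$, both with annihilator $N_\ell$, such that
the order of $y'/y$ in $k^\times$ is divisible by $\ell$.
\end{lemma}
\begin{proof}
Let $\zeta=\prod_u (1-q_u^{-n})^{-1}<\infty$, where $u$ runs over the
primes of $A$. We choose $i \geq 1$ such that $q^{si}-1$ is divisible by
a power $\ell^e>\zeta$, and set $N_\ell=(b^i-1)$. By (D3), we have
$\phi[N_\ell]=\F_{q^{si}}$. By (D2), at least $q^{si}/\zeta$ of its
elements have annihilator $N_\ell$. The elements of $\F_{q^{si}}^\times$
of order prime to $\ell$ form a subgroup with fewer than $q^{si}/\zeta$
elements. Hence we can take $y$ and $y'$ in different cosets of this
subgroup.
\end{proof}
We fix such an ideal $N_\ell$ for each $\ell$. Its property is not
affected by rescaling.

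\subsection{Construction of the measures}
We fix a place $w \neq v,\infty$. Let $K=F_w$, with ring of integers
$\cO_K$ and uniformizer $\varpi$. We set $U_K^1=1+\varpi\cO_K$. Let $h$
be the order of $w$ in the class group of $A$. We choose a generator $a$
of $w^h$, and rescale $\phi$ so that the polynomial $\phi_a$ is monic.

Let $T$ be the $w$-adic Tate module of $\phi$, and $V=T \otimes K$.
We have $D \otimes_F K=\End_K(V)$, and we identify $V/T$ with
$\phi[w^\infty] \subset k$ as an $\cO$-module. We set
$V^\times=V \setminus \{0\}$.

We say that $\beta \in \cO$ is \emph{normalized} if it is monic and
separable, and its kernel lies in $\phi[w^\infty]$. For example,
$\phi_a$ is normalized. For a normalized $\beta$ and
$\lambda \in \phi[w^\infty]$, we have
\begin{equation}\label{dist}
\beta(X)-\lambda=\prod_{\lambda' \in \phi[w^\infty],\ \beta\lambda'=\lambda}
(X-\lambda').
\end{equation}

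Let $R$ be a commutative $k$-algebra. The ring $\cO$ acts on the additive
group of $R$. We say that $y \in R$ is \emph{admissible} if it is killed
by a non-zero ideal $N \subset A$ prime to $w$. We allow $v$ to divide
$N$. The ring $\cO[1/a]$ acts on the points killed by $N$ through
$\cO/N\cO$.

If $y$ is admissible and $\lambda \in \phi[w^\infty]$ is non-zero, then
$y-\lambda \in R^\times$. Indeed, for $b' \in N \setminus w$, the element
$y-\lambda$ divides $\phi_{b'}(y-\lambda)=-\phi_{b'}(\lambda) \in k^\times$.

Let $f \in S(V^\times)$, extended by zero to $V$. For large $j$, the
function $f_j=f \circ a^j$ is invariant under translation by $T$.
We regard it as a finitely supported function on $\phi[w^\infty]$, which
vanishes at $0$. For an admissible $y$, we set
\begin{equation}\label{defmu}
\mu_y(f)=\prod_{\lambda \in \phi[w^\infty] \setminus \{0\}}
(a^{-j}y-\lambda)^{f_j(\lambda)} \in R^\times.
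\end{equation}
Here and below, $\gamma y$ denotes the action of $\gamma \in \cO[1/a]$
on $y$.

\begin{lemma}\label{welldef}
The product \eqref{defmu} is independent of $j$, and defines
$\mu_y \in M(V^\times,R^\times)$. For a normalized $\beta$, we have
$\beta\mu_y=\mu_{\beta y}$.
\end{lemma}
\begin{proof}
For an admissible $z$, the identity \eqref{dist} gives
\[
\prod_{\lambda}(\beta z-\lambda)^{f_j(\lambda)}
=\prod_{\lambda'}(z-\lambda')^{f_j(\beta\lambda')}.
\]
We obtain the first assertion by taking $\beta=\phi_a$ and $z=a^{-j-1}y$,
and the second by taking $z=a^{-j}y$.
\end{proof}
The formation of $\mu_y$ commutes with homomorphisms of $k$-algebras.

\begin{lemma}\label{finite}
Let $y \in k$ be admissible. Then $\mu_y$ maps the $U_K^1$-invariant
functions in $S(V^\times)$ into a finite subgroup of $k^\times$.
\end{lemma}
\begin{proof}
In (D3), we may replace $(s,b)$ by $(is,b^i)$. Hence we may assume that
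$b \in U_K^1$ and $y \in \F_{q^s}$. The $q^s$-th power map is the action
of $b$. It fixes $y$, and hence $a^{-j}y$. If $f$ is $U_K^1$-invariant,
this map only permutes the factors of \eqref{defmu}. Therefore
$\mu_y(f) \in \F_{q^s}^\times$.
\end{proof}

\section{Group action on the measures}\label{s3}
In this section, we introduce the lattices, and show that each $\mu_y$ is
fixed by one of them. We also give a test for invariance under $\SL(V)$.

\subsection{Review on congruence subgroups}
Let $G=\SL_1(D)$, so that $G(K)=\SL(V)$. For a place $u$, let $\A^u$ be
the ring of adeles of $F$ outside $u$. The strong approximation theorem
(cf.\ \cite{Pr}) says that
\begin{equation}\label{sa}
\text{$G(F)$ is dense in $G(\A^u)$ for every $u \neq v,\infty$.}
\end{equation}
In particular, $G(F)$ is dense in $\SL(V)$.

Let $U_0 \subset G(\A^w)$ be the compact open subgroup of all $(g_u)$
such that $g_u$ lies in the completion $\cO_u$ for $u \neq \infty$, and
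$g_\infty-1$ has positive valuation. By a \emph{congruence subgroup}, we
mean a group $G(F) \cap U$, where $U$ is an open subgroup of $U_0$.
We set $\Gamma_0=G(F) \cap U_0 \subset \cO[1/a]^\times$.

Since $D$ and $D_\infty$ are division algebras, congruence subgroups are
discrete and cocompact in $\SL(V)$. They are torsion-free. Indeed,
$\Gamma_0$ lies in a pro-$p$ subgroup of $D_\infty^\times$, and
$\gamma^p=1$ implies $(\gamma-1)^p=0$.

Let $Y$ be $V^\times$ or its quotient by a closed subgroup of $K^\times$.
Let $S \subset S(Y)$ be an $\SL(V)$-stable subgroup, and let $B$ be an
abelian group.

\begin{definition}
An element of $\Hom(S,B)$ is \emph{periodic} if it is fixed by a
congruence subgroup, and \emph{invariant} if it is fixed by $\SL(V)$.
\end{definition}
The periodic elements form a $G(F)$-stable subgroup. By \eqref{sa}, the
action of $G(F)$ on this subgroup extends uniquely to an action of
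$G(\A^w)$ with open stabilizers.

\begin{lemma}\label{orbit}
Assume that $\mu \in \Hom(S,B)$ is not invariant. \\
{\rm 1}.\ The $G(F)$-orbit of $\mu$ is infinite. \\
{\rm 2}.\ There is $g \in G(F)$ such that $g\mu-\mu$ is not invariant.
\end{lemma}
\begin{proof}
For each $f \in S$, the function $g \mapsto \mu(f \circ g)$ on $\SL(V)$
is locally constant. Hence the stabilizer of $\mu$ is closed. If the
orbit were finite, the stabilizer would have finite index, by the density
of $G(F)$. Since $\SL(V)$ has no proper subgroup of finite index, the
first assertion follows.

Suppose that $g\mu-\mu$ is invariant for all $g \in G(F)$. By density,
this holds for all $g \in \SL(V)$. Then $g \mapsto g\mu-\mu$ is a
homomorphism. It is zero because $\SL(V)$ is perfect, which is a
contradiction.
\end{proof}

\subsection{Action of the lattice}
Let $S^0 \subset S(V^\times)$ be the subgroup of
$\cO_K^\times$-invariant functions. For $g \in \mathrm{GL}(V)$, we set
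\[
c_g=1_{g^{-1}T}-1_T \in S^0.
\]
These functions satisfy
\begin{equation}\label{cg}
c_{gg'}=c_g \circ g'+c_{g'}.
\end{equation}

\begin{proposition}\label{action}
Let $y \in R$ be admissible and $\gamma \in \Gamma_0$. Then we have
$\gamma\mu_y=\mu_{\gamma y}$ and
\begin{equation}\label{cocycle}
y \cdot \mu_y(c_\gamma)=\gamma y \quad \text{in $R$}.
\end{equation}
In particular, $\mu_y$ is periodic. It is also fixed by a positive power
of $a$.
\end{proposition}
\begin{proof}
We take $i \geq 0$ such that $\beta=a^i\gamma$ and $a^i\gamma^{-1}$ lie
in $\cO$. Their product is $\phi_{a^{2i}}$. Hence $\beta$ is separable,
with kernel in $\phi[w^\infty]$. Since $\gamma-1$ has positive valuation
at $\infty$, we have
$\deg_\tau(\beta-\phi_{a^i})<\deg_\tau \phi_{a^i}$. Hence $\beta$ is
monic, and so it is normalized. Lemma \ref{welldef}, applied to $\beta$
and $\phi_a$, gives $\gamma\mu_y=\mu_{\gamma y}$.

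We set $z=a^{-i}y$. The function $c_\beta$ is the characteristic function
of $\ker\beta \setminus \{0\}$. Hence \eqref{dist} for $\lambda=0$ gives
$z \cdot \mu_z(c_\beta)=\beta z=\gamma y$. In the same way,
$z \cdot \mu_z(c_{a^i})=y$. Since $c_\gamma \circ a^i=c_\beta-c_{a^i}$,
we have $\mu_y(c_\gamma)=\mu_z(c_\beta)\,\mu_z(c_{a^i})^{-1}$.
These equalities imply \eqref{cocycle}.

If $N$ is prime to $w$ and kills $y$, the elements of $\Gamma_0$ and the
powers of $a$ which are congruent to $1$ modulo $N$ fix $y$. This shows
the last two assertions.
\end{proof}

\begin{lemma}\label{test}
Let $\mu \in \Hom(S^0,B)$ and $g \in \SL(V)$. \\
{\rm 1}.\ If $\mu$ is invariant, then $\mu(c_g)=0$. \\
{\rm 2}.\ If $g\mu=\mu$, then $\mu(c_g \circ x)=\mu(c_g)$ for all
$x \in K^\times$.
\end{lemma}
\begin{proof}
If $\mu$ is invariant, $g \mapsto \mu(c_g)$ is a homomorphism on the
perfect group $\SL(V)$ by \eqref{cg}. This proves the first assertion.
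Since $gx=xg$, the formula \eqref{cg} gives
$c_g \circ x-c_g=c_x \circ g-c_x$. This proves the second.
\end{proof}

\section{Preliminaries on Drinfeld's upper half space}\label{s4}
In this section, we attach units, line bundles and $1$-forms to measures.

Let $\C$ be the completion of an algebraic closure of $K$. All spaces are
considered over $\C$. The points of $\bH$ are the injective $K$-linear
maps $z \colon V \to \C$, taken up to scalars. For $x,x' \in V^\times$,
the ratio $x/x'$ is a unit on $\bH$. The group $\SL(V)$ acts so that
$g(x/x')=gx/gx'$. Let $\|\cdot\|$ denote the usual norm on $V$ with unit
ball $T$, and also its dual norm. The affinoids
\[
\bH_r=\bigl\{z \bigm| |z(x)| \geq |\varpi|^r\|x\|\|z\|
\ \text{for all $x \in V$}\bigr\} \quad (r \geq 0)
\]
form an admissible covering of the connected space $\bH$
(cf.\ \cite[\S 1]{SS}).

For a congruence subgroup $\Gamma$, we set $X_\Gamma=\Gamma\backslash\bH$.
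By \cite{Mu} and \cite{Ku}, this is a connected smooth projective variety
of dimension $n-1$. Equivariant coherent sheaves on $\bH$, and their
invariant sections, descend to $X_\Gamma$. They are algebraic by the
rigid GAGA theorem. By cocompactness, we have $\Gamma\bH_r=\bH$ for large
$r$.

\subsection{Units}
Let $J \subset K^\times$ be an open subgroup of finite index. We set
$Y_J=V^\times/J$ and $P=V^\times/K^\times$. These spaces are compact.
For a measure $\mu$ on $Y_J$, we write $\bar\mu$ for its push-forward to
$P$.

We choose a continuous section $\theta \colon Y_J \to V^\times$.
Let $\mu \in M_0(Y_J,\Z)$. For a finite partition of $Y_J$ into open sets
$E$, with points $y_E \in E$, the Riemann product
$\prod_E \theta(y_E)^{\mu(E)}$ is a unit on $\bH$, since the exponents
have sum zero.

\begin{lemma}\label{unit}
{\rm 1}.\ The Riemann products converge to a unit $I(\mu)$ on $\bH$, and
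this defines an $\SL(V)$-equivariant homomorphism
$M_0(Y_J,\Z) \to \cO(\bH)^\times/J$. \\
{\rm 2}.\ If $I(\mu)$ is an $m$-th power in $\cO(\bH)^\times$, then
$\bar\mu \equiv 0 \bmod m$.
\end{lemma}
\begin{proof}
We prove the first assertion. If $\|x'-x\| \leq \varepsilon\|x\|$, then
$|x'/x-1| \leq \varepsilon|\varpi|^{-r}$ on $\bH_r$. When this bound is
less than $1$, it is inherited by products of integral powers of such
ratios. Hence the ratio of two Riemann products tends to $1$ uniformly on
$\bH_r$ as the partitions become fine. So the limit exists and is a unit.
If we multiply $\theta$ by a continuous map $Y_J \to J$, the limit is
multiplied by an element of the closed subgroup $J$. Hence the class of
$I(\mu)$ is independent of $\theta$, and this implies the equivariance.

We prove the second assertion. For a lattice $\Lambda \subset V$, let
$\bH_\Lambda \subset \bH$ be the affinoid on which all elements of
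$\Lambda \setminus \varpi\Lambda$ have the same absolute value.
Its reduction is the complement of the rational hyperplanes in a
projective space. These hyperplanes are given by equations $x_L=0$, where
$x_L$ spans a line $L \subset \Lambda/\varpi\Lambda$. Let $B_L \subset P$
be the set of points which reduce to $L$. Every sufficiently fine Riemann
product, scaled to have norm one on $\bH_\Lambda$, reduces to a constant
multiple of
\[
\prod_L x_L^{\bar\mu(B_L)}.
\]
Hence the same is true of $I(\mu)$. If $I(\mu)$ is an $m$-th power, so is
its reduction, and then $m$ divides every $\bar\mu(B_L)$.
For $x \in T \setminus \varpi T$, $\Lambda=\cO_Kx+\varpi^jT$ and the line
$L$ spanned by $x$, the set $B_L$ is the ball of radius $|\varpi|^{j+1}$
around $x$. The characteristic functions of these balls generate $S(P)$.
\end{proof}

\subsection{Line bundles and coverings}
We consider the following two cases:
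\begin{equation}\label{cases}
J=a^{\Z}U_K^1 \ \text{and} \ p \nmid m, \qquad \text{or} \qquad
J=K^\times \ \text{and} \ m=p.
\end{equation}
In both, there is a homomorphism $\rho \colon J \to \C^\times$ such that
$\rho(x)^m=x$. In the first case, we choose an $m$-th root of $a$, and use
that $U_K^1$ is uniquely $m$-divisible.

Let $\Gamma$ be a congruence subgroup, and let
$\mu \in M_0(Y_J,\Z/m)^\Gamma$. The group $S(Y_J)/\Z 1_{Y_J}$ is free,
being the union of a sequence of finitely generated free groups, each a
direct summand of the next. Hence $\mu$ lifts to
$\tilde\mu \in M_0(Y_J,\Z)$. We set $u_\mu=I(\tilde\mu)$.

\begin{lemma}\label{bundle}
{\rm 1}.\ There is a $1$-cocycle $(e_\gamma)$ of $\Gamma$ in
$\cO(\bH)^\times$ such that $e_\gamma^m=\gamma u_\mu/u_\mu$. \\
{\rm 2}.\ If $p \nmid m$, the Kummer covering $t^m=u_\mu$ of $\bH$
descends to an \'etale torsor on $X_\Gamma$ under the group of $m$-th
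roots of unity. \\
{\rm 3}.\ Let $\mu_1,\ldots,\mu_r \in M_0(Y_J,\Z/m)^\Gamma$. The group
generated by $\bar\mu_1,\ldots,\bar\mu_r$ is a subquotient of
$\Pic(X_\Gamma)[m]$.
\end{lemma}
\begin{proof}
The measures $(\gamma\tilde\mu-\tilde\mu)/m$ form a $1$-cocycle in
$M_0(Y_J,\Z)$. Let $b_\gamma$ be their images under $I$. By
Lemma \ref{unit}.1, there are $x_\gamma, x_{\gamma,\delta} \in J$ such that
\[
\gamma u_\mu/u_\mu=x_\gamma b_\gamma^m, \qquad
b_\gamma \cdot \gamma b_\delta=x_{\gamma,\delta}\,b_{\gamma\delta}.
\]
These imply $x_{\gamma,\delta}^m=x_{\gamma\delta}/(x_\gamma x_\delta)$.
Applying $\rho$, we obtain
$x_{\gamma,\delta}=\rho(x_{\gamma\delta})/(\rho(x_\gamma)\rho(x_\delta))$.
Hence $e_\gamma=\rho(x_\gamma)b_\gamma$ is a cocycle as in the first
assertion. The rule $\gamma t=e_\gamma t$ gives the second.

We prove the third assertion. The cocycle attached to $\mu_i$ defines
$L_i \in \Pic(X_\Gamma)[m]$. Suppose that $\bigotimes_i L_i^{n_i}$ is
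trivial. Then the corresponding product of cocycles has the form
$\gamma e/e$ for a unit $e$ on $\bH$. The function
$e^{-m}\prod_i u_{\mu_i}^{n_i}$ is $\Gamma$-invariant, and hence constant.
Thus $I(\sum_i n_i\tilde\mu_i)$ is an $m$-th power, and
$\sum_i n_i\bar\mu_i=0$ by Lemma \ref{unit}.2. Therefore
$L_i \mapsto \bar\mu_i$ defines a homomorphism on the group generated by
the $L_i$.
\end{proof}

\subsection{Differential forms}
We fix $x_0 \in V^\times$. The map $x \mapsto \dlog(x/x_0)$ from $P$ to
the Banach space $\Omega^1(\bH_r)$ is continuous, and hence uniformly
continuous. For $\nu \in M_0(P,\F_p)$, the Riemann sums
$\sum_E \nu(E)\dlog(x_E/x_0)$ therefore converge to a closed form
$\omega_\nu$ on $\bH$. Since $\nu$ has total mass zero, $\omega_\nu$ is
independent of $x_0$. Hence $g\omega_\nu=\omega_{g\nu}$ for $g \in \SL(V)$.

\begin{lemma}\label{approx}
Let $x \in V^\times$, $r \geq 0$ and $\varepsilon>0$. There is a finite
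partition of $P$ into open sets with the following property. If
$\nu \in M_0(P,\F_p)$ agrees on its members with the difference
$\delta_x-\delta_{x_0}$ of Dirac measures, then $\omega_\nu-\dlog(x/x_0)$
has norm at most $\varepsilon$ in $\Omega^1(\bH_r)$.
\end{lemma}
\begin{proof}
We take a partition on whose members $x' \mapsto \dlog(x'/x_0)$ varies by
at most $\varepsilon$. By the ultrametric inequality, the Riemann sums of
$\nu-\delta_x+\delta_{x_0}$ for all finer partitions have norm at most
$\varepsilon$.
\end{proof}

\section{Statement of main theorem}\label{s5}
In this section, we define the congruence kernel and state
Theorem \ref{main}. We deduce the theorem from Proposition \ref{key},
whose proof is postponed to \S \ref{s6}.

\subsection{Congruence kernel}
Let $\{\Sigma_j \to \bH\}_{j \geq 1}$ be Drinfeld's tower
(cf.\ \cite{Dr1} and \cite{Gen}). The covering $\Sigma_j$ is an \'etale
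torsor under the unit group of a finite quotient of the maximal order in
a central division algebra over $K$. We use only that this unit group is
an extension of a cyclic group by a normal $p$-subgroup.

\begin{definition}
A finite \'etale covering of $X_{\Gamma_0}$ is \emph{modular} if its
pull-back to some $\Sigma_j$ is split. The \emph{congruence kernel}
$\mathcal{C} \subset \pi_1(X_{\Gamma_0})$ is the intersection of the open
subgroups which correspond to pointed connected modular coverings.
\end{definition}
Modular coverings are stable under fibre products. They include
$\Gamma\backslash\bH$ for every subgroup $\Gamma \subset \Gamma_0$ of
finite index, as well as the coverings which arise from Drinfeld's tower.

\subsection{Main results}
For a prime $\ell \neq p$, we consider the following two conditions:
\begin{itemize}
\item[(i)] $\ell$ divides $(q_v^n-1)/(q_v-1)$ and does not divide $h$;
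\item[(ii)] the ideal $w$ has a generator congruent to $1$ modulo the
ideal $N_\ell$ in Lemma \ref{Nl}.
\end{itemize}
When we use (ii), we take $a$ to be such a generator.

\begin{proposition}\label{key}
{\rm 1}.\ For every finite partition of $P$ into open sets and every
$\nu \in M_0(P,\F_p)$, some periodic element of $M_0(P,\F_p)$ agrees with
$\nu$ on the members of the partition. \\
{\rm 2}.\ Let $\ell \neq p$ satisfy {\rm (i)} or {\rm (ii)}, and let
$J=a^{\Z}U_K^1$. There are a power $m$ of $\ell$ and a periodic
$\mu \in M_0(Y_J,\Z/m)$ such that $\bar\mu$ is not invariant.
\end{proposition}

\begin{theorem}\label{main}
{\rm 1}.\ There is a congruence subgroup $\Gamma$ such that the cotangent
bundle of $X_\Gamma$ is generated by global closed $1$-forms. For every
congruence subgroup, the cotangent bundle is ample. \\
{\rm 2}.\ As $\Gamma$ runs over the congruence subgroups, both
$\dim_{\C} H^0(X_\Gamma,\Omega^1)$ and $\dim_{\F_p}\Pic(X_\Gamma)[p]$ are
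unbounded. \\
{\rm 3}.\ Let $\ell \neq p$ satisfy {\rm (i)} or {\rm (ii)}. Then
$\mathcal{C}$ has a continuous surjection onto $(\Z/\ell)^r$ for every $r$. \\
{\rm 4}.\ For $\ell$ as in {\rm 3}, there are $c>0$ and a decreasing
sequence of congruence subgroups $\Gamma_i$ of unbounded index such that
\[
\dim_{\F_\ell}\Pic(X_{\Gamma_i})[\ell] \geq
c\,[\Gamma_0:\Gamma_i]^{1/(n+1)}.
\]
\end{theorem}

\begin{proof}
We prove the first assertion. We set $d=n-1$. We extend $x_0$ to a basis
$x_0,\ldots,x_d$ of $V$, and set $z_i=x_i/x_0$. To a closed form
$\omega=\sum_i \alpha_i\,dz_i$, we attach its jet $(\alpha,H)$, where
$\alpha=(\alpha_i)$ and $H$ is the symmetric matrix
$(\partial\alpha_i/\partial z_j)$. The jets lie in a free module of rank
$d+d(d+1)/2$, and the jets of
\begin{equation}\label{forms}
\dlog z_i, \quad \dlog(z_i+1), \quad \dlog(z_i+z_j) \ \ (i<j)
\end{equation}
form a basis of it on $\bH$. Indeed, the first two forms involve only the
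entries $\alpha_i$ and $H_{ii}$, with determinant
$z_i^{-2}(z_i+1)^{-2}$. The third has $H_{ij}=-(z_i+z_j)^{-2}$ as its only
entry above the diagonal.

We take $r$ such that $\Gamma_0\bH_r=\bH$. By Proposition \ref{key}.1 and
Lemma \ref{approx}, we can approximate the forms \eqref{forms} on $\bH_r$
by forms $\omega_\nu$ with $\nu$ periodic. If the approximations are close
enough, their jets still form a basis on $\bH_r$. Let $\Gamma$ be a
congruence subgroup which is normal in $\Gamma_0$ and fixes these finitely
many $\nu$. The $\Gamma_0$-translates of the $\omega_\nu$ span a space
$W \subset H^0(X_\Gamma,\Omega^1)$ of closed forms. At each point of
$\bH$, every pair $(\alpha,H)$ is the jet of an element of $W$.
In particular, $W$ generates the cotangent bundle.

Consider the map which sends a non-zero tangent vector $\xi$ at a point
$z$ to the linear form $\omega \mapsto \omega_z(\xi)$ on $W$. Its
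derivative in the direction $(\dot z,\dot\xi)$ is the linear form
$\omega \mapsto {}^t\dot z H\xi+{}^t\alpha\dot\xi$. Since $\alpha$ and
$H\xi$ can be prescribed arbitrarily, this derivative is injective.
Hence the induced map from the projectivized tangent bundle of $X_\Gamma$
to a projective space is unramified, and so it is finite. It is defined
by sections of the tautological bundle $\cO(1)$. Therefore the cotangent
bundle of $X_\Gamma$ is ample. This property passes in both directions
along finite \'etale coverings, so that it holds for all congruence
subgroups.

We prove the second assertion. The forms $\dlog(x/x_0)$, for distinct
points $x \neq x_0$ of $P$, are linearly independent over $\C$, as their
residues show. Linear independence of finitely many vectors in
$\Omega^1(\bH_r)$ is an open condition. Hence Proposition \ref{key}.1 and
Lemma \ref{approx} give arbitrarily many independent forms fixed by a
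congruence subgroup. By Proposition \ref{key}.1, the periodic elements of
$M_0(P,\F_p)$ form an infinite-dimensional space. The claim on the Picard
group follows from Lemma \ref{bundle}.3.

We prove the third assertion. Let $m$ and $\mu$ be as in
Proposition \ref{key}.2. Let $\mathcal{E}$ be the group of classes in
$\cO(\bH)^\times/(\cO(\bH)^\times)^m$ which become $m$-th powers on some
$\Sigma_j$. For a fixed $j$, Kummer theory embeds these classes into
$\Hom(\Delta,\Z/m)$, where $\Delta$ is the Galois group of a connected
component of $\Sigma_j$ over $\bH$. The group $\Delta$ is cyclic modulo a
normal $p$-subgroup. Since these groups of classes increase with $j$, we
obtain $|\mathcal{E}| \leq m$.

By Lemma \ref{orbit}.1, there are $G(F)$-translates $\mu_1,\mu_2,\ldots$
of $\mu$ with distinct push-forwards. By Lemma \ref{unit}.2, the units
$u_{\mu_i}$ are distinct modulo $m$-th powers. By Lemma \ref{bundle}.2,
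each $\mu_i$ gives a torsor on some $X_\Gamma$, and hence a continuous
character $\chi_i \colon \mathcal{C} \to \Z/m$. Suppose that
$\chi_i=\chi_{i'}$. The difference of the two torsors, on a common
$X_\Gamma$, is given by a character of $\pi_1(X_\Gamma)$ whose kernel is
open and contains $\mathcal{C}$. By compactness, this difference is split
by a modular covering, and hence by some $\Sigma_j$. This means that
$u_{\mu_i}/u_{\mu_{i'}}$ lies in $\mathcal{E}$. Thus each character occurs
at most $m$ times among the $\chi_i$. Hence the group of continuous
characters $\mathcal{C} \to \Z/m$ is infinite. Since it is killed by $m$,
its $\ell$-torsion is infinite too. This proves the third assertion.

We prove the fourth assertion. We choose a place $u \neq v,w,\infty$ such
that $\mu$ is fixed by an open subgroup $U^u \times \SL_n(A_u)$ of $U_0$,
where $A_u$ is the completion of $A$. Let $\pi$ be a uniformizer of $A_u$.
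The measure $\bar\mu$ is not fixed by $G(F_u)$. Otherwise it would be
fixed by $G(F) \cap (U^u \times G(F_u))$, which is dense in $\SL(V)$ by
\eqref{sa}.

For $j \in \Z$, let $N_j \subset \SL_n(F_u)$ be the group of matrices
$\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ with a row
vector $x \in \pi^jA_u^{n-1}$. The groups $\SL_n(A_u)$ and $N_{-1}$
generate $\SL_n(F_u)$, as one sees from commutators of elementary
matrices. Hence $N_{-1}$ does not fix $\bar\mu$. Let
$g=\diag(\pi^{n-1},\pi^{-1},\ldots,\pi^{-1})$. Let $i \geq 1$ and $j=ni$.
Then $N_{j-1}$ does not fix $g^i\bar\mu$. On the other hand, $g^i\mu$ is
fixed by the principal congruence subgroup $K_j \subset \SL_n(A_u)$ of
level $\pi^j$. We set $\Gamma_i=G(F) \cap (U^u \times K_j)$.

Let $W$ be the finite $\ell$-group generated by the
$\SL_n(A_u)$-translates of $g^i\bar\mu$. By Lemma \ref{bundle}.3, it is a
subquotient of $\Pic(X_{\Gamma_i})[m]$. The $p$-group $N_{j-1}/N_j$ acts
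non-trivially on $W$, and hence on $W/\ell W$, because $\ell \neq p$.
Thus $W \otimes \overline{\F}_\ell$ contains a character of $N_0/N_j$
which is non-trivial on $N_{j-1}$. Since $n-1 \geq 2$, the group
$\SL_{n-1}(A_u)$ permutes all such characters transitively. Therefore
\[
\dim_{\F_\ell}\Pic(X_{\Gamma_i})[\ell] \geq \dim_{\F_\ell} W/\ell W
\geq q_u^{j(n-1)}-q_u^{(j-1)(n-1)} \geq \tfrac12\, q_u^{j(n-1)}.
\]
By \eqref{sa}, the index $[\Gamma_0:\Gamma_i]$ is a constant times
$q_u^{j(n^2-1)}$. This gives the required inequality.
\end{proof}

\begin{corollary}
{\rm 1}.\ If $A=\F_q[t]$, the congruence kernel is infinite for all $v$
and $w$. \\
{\rm 2}.\ For every $D$ and every prime $\ell \neq p$, the assertions
{\rm 3} and {\rm 4} of Theorem \ref{main} hold for a set of places $w$ of
positive Dirichlet density.
\end{corollary}
\begin{proof}
If $A=\F_q[t]$, then $h=1$, and any prime factor of $(q_v^n-1)/(q_v-1)$
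satisfies (i). The condition (ii) says that $w$ is trivial in a finite ray
class group of $A$. Hence the second assertion follows from the Chebotarev
density theorem.
\end{proof}

\begin{remark}
The lattices in \cite{CS} are commensurable with the image of $\Gamma_0$
in $\mathrm{PGL}(V)$ for $A=\F_q[t]$ and places $v$ and $w$ of degree one.
\end{remark}

\section{Proof of Proposition \ref{key}}\label{s6}
In this section, we prove the two parts of Proposition \ref{key}
separately. For $f \in S^0$, we set
\[
f^\natural=\sum_{i \in \Z} f \circ \varpi^i \in S(P).
\]
Since $V^\times/\cO_K^\times \simeq P \times \Z$, the map
$f \mapsto f^\natural$ identifies $S(P)$ with the coinvariants of $S^0$
under $\varpi$. It commutes with $\SL(V)$.

We set $R_t=k[X]/(X^t)$ for $t \geq 1$. The point $X \in R_t$ is killed by
$v^t$, so that it is admissible. For $\gamma \in \cO[1/a]$, we define
$\partial\gamma \in k$ by $\gamma X=(\partial\gamma)X$ in $R_2$. The map
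$\partial$ is a ring homomorphism which kills $v$. Hence it factors
through an embedding of the residue field $\F_{q_v^n}$ of $\cO_v$ into $k$.

\subsection{Coefficients prime to $p$}
We first find an admissible $y \in k$ fixed by $a$, and
$\gamma \in \Gamma_0$, such that $\mu_y(c_\gamma)$ has order divisible by
$\ell$.

Assume (i). We take $y=0$. The formula \eqref{cocycle} for $X \in R_2$
gives $\mu_0(c_\gamma)=\partial\gamma$ for all $\gamma \in \Gamma_0$.
The group $G(F_v)$ contains the roots of unity of order dividing
$(q_v^n-1)/(q_v-1)$ in an unramified maximal subfield of $D_v$. Hence, by
\eqref{sa}, there is $\gamma \in \Gamma_0$ such that $\partial\gamma$ has
order $\ell$.

Assume (ii). We take $y$ and $y'$ as in Lemma \ref{Nl}. The element $a$
fixes $y$. By \eqref{sa} and (D2), the group $\Gamma_0$ maps onto
$\SL(\phi[N_\ell])$, which is transitive on the points with annihilator
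$N_\ell$. Hence there is $\gamma \in \Gamma_0$ with $\gamma y=y'$.
By \eqref{cocycle}, we have $\mu_y(c_\gamma)=y'/y$.

In both cases, we restrict $\mu_y$ to the $U_K^1$-invariant functions, and
let $\mu$ be its $\ell$-primary component. By Lemma \ref{finite}, we may
regard $\mu$ as taking values in $\Z/m$ for a power $m$ of $\ell$.
It is periodic and fixed by $a$. Hence it defines a periodic measure on
$Y_J$, whose value at $\sum_{i \in \Z} f \circ a^i$ is $\mu(f)$.
Since $a \in \varpi^h\cO_K^\times$, we have
\[
\bar\mu(c_\gamma^\natural)=\sum_{i=0}^{h-1}\mu(c_\gamma \circ \varpi^i)
=h\,\mu(c_\gamma) \neq 0.
\]
Here the second equality is trivial under (ii), where $h=1$. Under (i),
it follows from Lemma \ref{test}.2, because $\gamma$ fixes $\mu_0$.

By Lemma \ref{test}.1, applied to $f \mapsto \bar\mu(f^\natural)$, the
measure $\bar\mu$ is not invariant. By Lemma \ref{orbit}.2, there is
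$g \in G(F)$ such that $g\bar\mu-\bar\mu$ is not invariant. The measure
$g\mu-\mu$ on $Y_J$ is periodic and has total mass zero. This proves
Proposition \ref{key}.2.

\subsection{Coefficients in $\F_p$}
\begin{lemma}\label{nonzero}
There is a non-zero periodic element of $M_0(P,\F_p)$.
\end{lemma}
\begin{proof}
Since $\Gamma_0$ is infinite, it contains an element $\gamma \neq 1$ with
$\partial\gamma=1$. If $\gamma X=X$ held in every $R_t$, then
$a^i\gamma$ and $\phi_{a^i}$ would be the same polynomial for large $i$,
which is false. Let $t \geq 2$ be the largest integer such that
$\gamma X=X$ in $R_t$. Then $\gamma X=X+cX^t$ in $R_{t+1}$ for some
$c \in k^\times$. Let $y=X \in R_t$. By \eqref{cocycle} for
$X \in R_{t+1}$, we have
\[
\mu_y(c_\gamma)=1+cX^{t-1} \neq 1 \quad \text{in $R_t^\times$}.
\]
The group $R_t^\times$ is the product of $k^\times$ and $1+XR_t$, and the
second factor is killed by a power $p^e$. Hence there is a homomorphism
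$R_t^\times \to \Z/p^e$ which does not kill $1+cX^{t-1}$. Composing it
with $\mu_y$, we obtain $\mu \in \Hom(S^0,\Z/p^e)$ with
$\mu(c_\gamma) \neq 0$.

Let $\sigma$ denote the action of $\varpi$ on $\Hom(S^0,\Z/p^e)$.
By Proposition \ref{action}, the element $\mu$ is periodic, and it is
fixed by $\gamma$ and by $\sigma^{Mp^r}$ for some $r \geq 0$ and some
$M$ prime to $p$. Let $\mathcal{M}$ be the group of periodic elements of
$\Hom(S^0,\Z/p^e)$ fixed by $\sigma^{p^r}$. It is stable under $\sigma$
and $G(F)$, and contains
\[
\mu'=\sum_{i=0}^{M-1}\sigma^{ip^r}\mu.
\]
By Lemma \ref{test}.2, we have $\mu'(c_\gamma)=M\mu(c_\gamma) \neq 0$.
Hence $\mu'$ is not invariant by Lemma \ref{test}.1, and $\mathcal{M}$ is
infinite by Lemma \ref{orbit}.1.

Since $p^e$ kills $\mathcal{M}$, the subgroup $\mathcal{M}[p]$ is
infinite. On this subgroup, we have $(\sigma-1)^{p^r}=0$. Hence the kernel
of $\sigma-1$ on $\mathcal{M}[p]$ is infinite. Its elements factor through
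$f \mapsto f^\natural$, and give infinitely many periodic elements of
$M(P,\F_p)$. Two of them have the same total mass, and we take their
difference.
\end{proof}

The next lemma is a case of the irreducibility of generalized Steinberg
representations in characteristic $p$ (cf.\ \cite{GK}). We include a
direct proof.

\begin{lemma}\label{irred}
Let $\mathcal{N} \subset S(P) \otimes \F_p$ be an $\SL(V)$-stable subspace
which contains a non-constant function. Then
$\mathcal{N}=S(P) \otimes \F_p$.
\end{lemma}
\begin{proof}
Let $f \in \mathcal{N}$ be non-constant. Transvections generate $\SL(V)$,
which is transitive on $P$. Hence $f'=f \circ g-f$ is non-zero for some
transvection $g$. The function $f'$ vanishes on the hyperplane fixed by
$g$. We choose a basis of $V$ in which the complement of this hyperplane
is $\{(1:x) \mid x \in K^{n-1}\}$. The support of $f'$ is compact, so that
it lies in $L=\varpi^{-i}\cO_K^{n-1}$ for some $i$.

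Translations of $K^{n-1}$ are induced by elements of $\SL(V)$.
The translates of $f'$ by $L$ span a non-zero subspace of $\mathcal{N}$,
on which $L$ acts through a finite $p$-group. This subspace contains a
non-zero fixed vector, which is necessarily a multiple of $1_L$.
Applying powers of $\diag(\varpi^{1-n},\varpi,\ldots,\varpi)$, we see that
$\mathcal{N}$ contains the characteristic functions of arbitrarily small
balls around $(1:0)$. The group $\SL_n(\cO_K)$ is transitive on the balls
of a given radius. Hence the assertion follows.
\end{proof}

\subsection{Conclusion}
It remains to prove Proposition \ref{key}.1. Let $\mathcal{P}$ be the
space of periodic elements of $M_0(P,\F_p)$, and let
$\mathcal{N} \subset S(P) \otimes \F_p$ be its annihilator. The space
$\mathcal{N}$ is stable under $G(F)$. Since $G(F)$ is dense and functions
have open stabilizers, it is stable under $\SL(V)$. By
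Lemma \ref{nonzero}, it is a proper subspace. By Lemma \ref{irred}, it
consists exactly of the constant functions.

Let $E_1,\ldots,E_r$ be a partition of $P$ into non-empty open sets.
The image of the map
\[
\mathcal{P} \to \F_p^r;\ \nu \mapsto (\nu(E_1),\ldots,\nu(E_r))
\]
is a subspace whose annihilator is spanned by $(1,\ldots,1)$. Hence the
image consists of all vectors with sum zero. This completes the proof of
Proposition \ref{key}, and hence of Theorem \ref{main}. \qed

\end{document}
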